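\documentclass[a4paper,11pt]{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{open}{Open question}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\Map}{\mathfrak{M}}
\newcommand{\map}{\mathfrak{m}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\ind}[1]{\mathbb{I}_{\{#1\}}}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\St}{St}

\title{Infinite Boltzmann planar maps with vertex degrees\\ of finite variance are recurrent}
\author{Claude}
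\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the dual of an infinite critical bipartite Boltzmann planar map is almost surely recurrent as soon as the degree of a typical vertex has finite variance. The same then holds for local limits of uniform planar maps with prescribed even vertex degrees of finite variance. The theorems of Benjamini \& Schramm and of Gurel-Gurevich \& Nachmias require bounded degrees and an exponential tail respectively, and they cover no power law. Our proof takes place in the Riemann uniformisation of the map. We show there that the squared diameters of the faces of degree $2d$ add up, on average, to at most a constant times $d^2$ times the density of such faces. We then decouple the scales by resampling the map inside conformally invariant random loops.
\end{abstract}

\section{Introduction}

The subject of this paper is the type problem, recurrence or transience of the simple random walk, for random planar maps whose vertex degrees are heavy-tailed. The problem was raised by Budd \& Curien \cite{BuC} and, for the maps related to the Cauchy process, by Budd, Curien \& Marzouk \cite{BCM}. In both papers the degrees have infinite variance. Here we solve it for every Boltzmann model in which the variance is finite. As in these references, the weights are put on the faces and the walk runs on the dual map.

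\paragraph{Boltzmann maps and their duals.}
Our maps are planar, bipartite and rooted at an oriented edge; the root-face is the face to the right of that edge. A sequence $\q=(q_k)_{k\ge1}$ of non-negative numbers gives a finite map $\map$ the weight $w(\map)=\prod_f q_{\deg(f)/2}$, where $f$ runs over the faces. Suppose that $\q$ is admissible and critical \cite{Bud,Cur}. Maps sampled according to $w$ and conditioned to have $n$ vertices then converge locally to an infinite, locally finite, one-ended map $\Map_\infty$ \cite{BjS,Ste}. We write $\Map_\infty^\dagger$ for its dual and $\pi_d$ for the probability that the root-face of $\Map_\infty$ has degree $2d$. Every law $\pi$ with $\pi_1<1$ arises in this way \cite[Theorem 3]{BL}. Our only assumption is
\begin{equation}\label{eq:FV}
\sum_{d\ge1} d\,\pi_d<\infty .
\end{equation}
The root-face is biased by its degree, so \eqref{eq:FV} says that the degree of a typical vertex of $\Map^\dagger_\infty$ has finite variance. For weights of order $c_\q^{-k}k^{-a}$, in the notation of \cite{BCM}, it means that $a>5/2$.

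\paragraph{Results.} Here is the main theorem.

\begin{thm}[Recurrence]\label{thm:main}
Let $\q$ be an admissible and critical weight sequence satisfying \eqref{eq:FV}. Then the simple random walk on $\Map_\infty^\dagger$ is almost surely recurrent.
\end{thm}

No regularity of the weights is needed. Condition \eqref{eq:FV} is also the hypothesis of the local limit theorem of Budzinski \& Louf \cite[Theorem 1]{BL}, whose limit in genus zero is a critical map. Passing to the duals gives a statement free of weights.

\begin{cor}
Let $M_n$ be uniform among the rooted planar maps with $f^n_j$ vertices of degree $2j$ for each $j\ge 1$ and no vertex of odd degree. Assume that the number of edges $N_n$ tends to infinity and that $f_j^n/N_n\to\alpha_j$, where $\alpha_1<1$, $\sum_j j\alpha_j=1$ and $\sum_j j^2\alpha_j<\infty$. Then the local limit of $M_n$ is almost surely recurrent.
\end{cor}

The second moment enters through a conformal estimate. Build each face of degree $2d$ from $2d$ unit equilateral triangles placed around a centre. The surface obtained from $\Map_\infty$ is conformally the plane. Normalise the embedding so that the root-face has its centre at $0$ and the farthest midpoint of its edges on the unit circle, and let $\delta(\cdot)$ denote the spherical diameter.

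\begin{thm}[Conformal size of the faces]\label{thm:intro_faces}
Under the assumptions of Theorem \ref{thm:main}, there exists $C<\infty$ such that for every $d\ge1$,
\[\E\Big[\sum_{f:\ \deg f=2d}\delta(f)^2\Big]\le C\,d\,\pi_d .\]
\end{thm}

We also prove that the effective conductance of a fixed conformal annulus around a vertex of the dual is tight, uniformly in the degree of that vertex (Theorem \ref{thm:annulus}).

\begin{rem}
Some moment assumption is necessary. Indeed, $\Map_\infty^\dagger$ is transient for $a\in(3/2,2)$ \cite{BuC}, so no moment of order smaller than $3/2$ can replace the variance. We expect the exponent $2$ to be optimal, but we do not prove it: the range $2\le a<5/2$, which contains the case $a=2$ of \cite{BCM}, is not treated here.
\end{rem}

\paragraph{Connections with earlier recurrence theorems.}
Benjamini \& Schramm \cite{BS} showed that local limits of finite planar graphs of bounded degree are recurrent. Gurel-Gurevich \& Nachmias \cite{GGN} relaxed the assumption to an exponential tail for the root degree; see \cite{Lee,Ben} for other proofs and extensions. Their result applies to $\Map_\infty$ itself \cite{BjS}, and to $\Map_\infty^\dagger$ when $\pi$ has an exponential moment. It is sharp for general local limits: for each $\beta<1$ there is a transient one whose degree tail is $O(\exp(-ck^\beta))$ \cite{GGN}. Theorem \ref{thm:main} must therefore use more than planarity and unimodularity, and the additional input is the spatial Markov property. To our knowledge, recurrence of $\Map^\dagger_\infty$ had not been established for any law $\pi$ with a power tail.

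Sums of squared diameters also govern the invariance principle of Gwynne, Miller \& Sheffield \cite{GMS}. There each cell is further weighted by its degree, which in view of Theorem \ref{thm:intro_faces} would call for a third moment, and the embedding is assumed to be ergodic modulo scaling. Scaling limits of conformal embeddings have recently been obtained for tree-weighted and Fortuin--Kasteleyn maps \cite{HY,OAI}. We use no scaling limit.

\paragraph{Techniques.}
In the uniformised picture the faces of $\Map_\infty$ are perfect conductors scattered in the plane, and the danger is that the large ones short-circuit the annuli. The small density of large faces does not rule this out, since they could sit where the embedding expands the most.

To prove Theorem \ref{thm:intro_faces} we replace a face by the region found by a peeling exploration which follows a Brownian motion and stops when the perimeters agree. This changes conformal sizes by a bounded factor. The Brownian paths are controlled by a deterministic inequality, and the overlaps of the explored regions by an exact gluing formula. To pass from one face to many, we surround faces by loops sampled from Werner's measure \cite{Wer}. This measure is local, so the interiors of the loops can be resampled independently. It is also scale invariant, so it detects Euclidean scales, which no local exploration can measure.

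Several ingredients have precedents. Peeling along a random walk is due to Benjamini \& Curien \cite{BC}, and peeling along a conformally invariant curve to Curien \cite{CurG}. Cutting a random surface along Werner's loop appears in the continuum in \cite{AHS}. Condition \eqref{eq:FV} is used in \cite{BL} to match perimeters exactly, as it is in Lemma \ref{lem:hit}. Charging each conductor its diameter is the idea of Schramm's transboundary extremal length \cite{Sch}, and binary trees of bad boxes are a standard device in dependent percolation, see for instance \cite{Szn}. Our method stops at the following marginal case.

\begin{open}
Is $\Map_\infty^\dagger$ recurrent when $a=5/2$, that is, when the variance diverges logarithmically?
\end{open}

\begin{center}
\begin{minipage}{.9\linewidth}
\emph{In the rest of the paper, $\q$ is an admissible and critical sequence satisfying \eqref{eq:FV}.}
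\end{minipage}
\end{center}

\paragraph{Notation.}
The positive constants $c,C$ may change from line to line and depend only on $\q$, unless a subscript says otherwise. We write $x\asymp y$ for $cy\le x\le Cy$. The spherical distance is $\sigma$, the spherical diameter is $\delta$ and the Euclidean diameter is $\diam$. If $B$ is a disc, $tB$ is the concentric disc with $t$ times its radius. Faces and edges are closed sets. For Koebe's theorems and for quasiconformal maps we refer to \cite{Pom,LV}.

\section{Peeling and surgery in the conformal embedding}

We first collect what we need about the edge-peeling process, following \cite{Bud,Cur}. We then describe the two settings in which our estimates are proved, and give two distortion lemmas.

\subsection{Pieces and filled-in explorations}

Let $W^{(\ell)}$ be the total weight of the finite maps whose root-face has degree $2\ell$, the root-face carrying no weight, with $W^{(0)}=1$. Let $\P^{(\ell)}$ be the corresponding probability measure, and $\P_\infty^{(\ell)}$ the law of the infinite Boltzmann map with such a root-face. Put $h(p)=2p\,4^{-p}\binom{2p}{p}\asymp\sqrt p$ for $p\ge1$, and $h(p)=0$ for $p\le0$. There is a constant $c_\q$ such that
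\[\nu(k)=q_{k+1}c_\q^k\quad(k\ge0),\qquad \nu(k)=2W^{(-1-k)}c_\q^k\quad(k\le-1)\]
defines a probability measure on $\Z$ for which $h$ is harmonic at all positive integers.

A \emph{piece} $\h$ is a finite rooted map with a distinguished simple face, the hole, which is not the root-face, and whose other faces are connected through edges. We write $2p(\h)$ for the degree of the hole, and $|\h|$ and $w(\h)$ for the sum of the degrees and the product of the weights of the other faces. Let $y$ be an oriented edge of a one-ended map $\map$. We say that $\h$ \emph{occurs at $y$} if $\map$, re-rooted at $y$, is obtained by gluing into the hole a map whose boundary need not be simple. That map is the \emph{outside} of the occurrence. We denote by $H$ the union of the faces of the occurrence.

The probability that $\h$ occurs at the root-edge of $\Map_\infty$ is
\begin{equation}\label{eq:p}
\p(\h)=w(\h)\,c_\q^{p-1}h(p),\qquad p=p(\h),
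\end{equation}
and on this event the outside has law $\P^{(p)}_\infty$. In particular $\pi_d=\nu(d-1)h(d)$, so that \eqref{eq:FV} reads $\sum_{k\ge1}k^{3/2}\nu(k)<\infty$. Formula \eqref{eq:p} also holds under $\P_\infty^{(\ell)}$, for pieces with a root-face of degree $2\ell$, if the weight of that face is replaced by $c_\q^{1-\ell}/h(\ell)$. This has the following consequence.

\medskip\noindent\textbf{Surgery principle.} \emph{Consider maps carrying a finite marking, under the product of $\P^{(\ell)}_\infty$ and the counting measure. A measurable injection between marked maps, which keeps the root-face and alters only a finite part of the map, multiplies this measure by the weight of the created faces divided by the weight of the destroyed faces.}
\medskip

Indeed, the domain of the injection splits into countably many sets, on each of which a fixed piece at the root is replaced by a fixed piece with the same perimeter.

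A \emph{peeling exploration} from $y$ is a sequence of pieces $\h_0\subset\h_1\subset\cdots$ occurring at $y$, where $\h_0$ is the face to the right of $y$. At each step an edge of the hole is selected without looking at the outside. Either a new face is discovered behind it, or it is glued to another edge of the hole, and the finite hole thus created is filled in. Put $P_n=p(\h_n)$ and $P_{-1}=1$. For an exploration from the root-edge of $\Map_\infty$, whatever the selection rule, $(P_n)_{n\ge-1}$ is the Markov chain which jumps from $x$ to $x+k$ with probability $\nu(k)h(x+k)/h(x)$. A jump $k=-\ell-1$ fills in an independent map of law $\P^{(\ell)}$.

\subsection{Reaching a prescribed perimeter}

\begin{lem}\label{lem:hit}
There are an integer $K$ and $c_0>0$ such that the following holds for every $d\ge1$ and every peeling exploration from the root-edge of $\Map_\infty$. With probability at least $2c_0$, the first time $n\ge0$ at which $P_n=d$ is finite and satisfies
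\begin{equation}\label{eq:success}
\max_{i\le n}P_i\le Kd\qquad\text{and}\qquad|\h_n|\le Kd^2 .
\end{equation}
Moreover $\sum_{n\ge0}\E[\ind{P_n\le Kd}/h(P_n)]\le Cd$.
\end{lem}

\begin{proof}
Consider the random walk with step law $\nu$. Let $u(x)$ be its expected number of visits to $x$, starting from $0$, before it becomes negative. By duality, $u$ is the renewal mass function of the weak ascending ladder heights, so it is bounded. The chain $(P_n)_{n\ge-1}$ visits $x$ on average $h(x)u(x-1)\le C\sqrt x$ times. This gives the last claim.

Let $u^-(i)$ be the probability that the walk started from $i$ enters $\{\dots,-1,0\}$ at $0$. The function $h(\cdot+1)-h(\cdot)$ is non-negative, harmonic at the positive integers and equal to $1$ at $0$. Hence $u^-(i)\le h(i+1)-h(i)\le C(i+1)^{-1/2}$. Splitting paths at their first minimum, we see that the paths from $j$ to $j$ which stay positive have total mass $\sum_{i<j}u^-(i)u(i)\le C\sqrt j$. Reversing the order of the steps gives the same bound for the paths from $x$ to $x$ which stay strictly below $x+j$, and the $h$-transform does not increase the mass of a closed path. Consequently, if $x=d-j\ge1$ with $j\ge1$, then $P$ visits $x$ at most $C\sqrt{\min(x,j)}$ times on average before it reaches $[d,\infty)$.

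A jump of size $k\ge j$ from $x$ has probability at most $C\nu(k)\sqrt{1+k/x}$, and $\min(x,j)(1+k/x)\le2k$. The probability that $P$ first enters $[d,\infty)$ above $d+b$ is therefore at most
\[C\sum_{j\ge1}\sum_{k>j+b}\sqrt k\,\nu(k)\le C\sum_{k>b}k^{3/2}\nu(k).\]
Fix $b$ such that this is at most $1/2$; for $d=1$, simply use that $P_0$ has law $\pi$. Steps of size $-1$ from $x\ge2$ have probability at least $c$. So, with probability bounded below, $P$ hits $d$ before exceeding $d+b$.

It remains to control the size. The two-boundary formula of \cite{CF}, with one boundary of length $2$, gives
\[W^{(\ell)}\,\E^{(\ell)}[2\,\#\mathsf{Edges}]=\frac{2\ell}{\ell+1}\binom{2\ell}{\ell}(c_\q/4)^{\ell+1}\le Cc_\q^\ell(\ell+1)^{-1/2}.\]
In a step from $x$, the filled-in hole thus adds at most $C\sum_{\ell<x}(\ell+1)^{-1/2}\le C\sqrt x$ to the mean size. The new face adds at most $C\sum_{k\ge0}(k+1)^{3/2}\nu(k)\le C$. All the steps from half-perimeters $x\le d+b$ therefore add at most $C\sum_{x\le d+b}x\le Cd^2$ on average, and Markov's inequality concludes.
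\end{proof}

\subsection{Resampling inside a loop}

Let $S$ be the Riemann surface built from equilateral triangles as in the introduction. Gill \& Rohde \cite[Theorem 1.1]{GR} proved that a one-ended local limit of finite triangulations of the disc, rooted at a uniform triangle whose distance to the boundary tends to infinity, is almost surely conformal to $\C$. This applies to $\Map_\infty$: triangulate the finite Boltzmann maps and remove one uniform triangle. The conformal type is unaffected by changes in a compact set. So $S$ is conformal to $\C$ under each $\P^{(\ell)}_\infty$ as well, and we identify the two.

Let $\mu$ be Werner's measure on simple loops \cite{Wer}. We use the following properties.
\begin{itemize}
\item A conformal bijection between two planar domains, not necessarily simply connected, sends the restriction of $\mu$ to the loops in the first domain to its restriction to the loops in the second.
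\item The loops of diameter at least $\theta r$ contained in a disc of radius $r$ have mass at most $C_\theta$. The loops going around a given round annulus have positive mass.
\item Almost every loop avoids a given countable set, for us the vertices.
\end{itemize}

Let $\gamma_1,\dots,\gamma_m$ be loops whose closed interiors are disjoint and do not contain the centre of the root-face. Let $O$ be the complement of their open interiors. Their \emph{exterior} consists of the faces which meet $O$, glued along the edges which meet $O$, with the loops drawn on them. It is a connected sub-map with finitely many holes. Each hole is finite and lies, with its boundary, inside one of the loops.

\begin{lem}\label{lem:markov}
Under $\P_\infty^{(\ell)}(\d\map)\mu(\d\gamma_1)\cdots\mu(\d\gamma_m)$, conditionally on the exterior, the holes are filled in independently, a hole of perimeter $2p$ with a map of law $\P^{(p)}$. The same is true for loops lying inside a loop $\gamma$, when $\P_\infty^{(\ell)}$ is replaced by the conditional law given the exterior of $\gamma$.
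\end{lem}

\begin{proof}
Fix the sub-map underlying the exterior. The loops which produce this sub-map lie in the planar domain formed by its open faces and its glued open edges. Neither this set of loops nor its $\mu$-measure depends on the contents of the holes. By the surgery principle, replacing one content of the holes by another multiplies the measure by the ratio of their weights, which is the first claim. The second follows in the same way, since the conditional law gives each filling a probability proportional to its weight.
\end{proof}

A \emph{frame} is one of the following two settings.
\begin{enumerate}
\item[(I)] The map has law $\P^{(\ell)}_\infty$ for some $\ell\ge1$. All vertices, and all faces but the root-face, are called \emph{free}. The \emph{reference points} are the centre of the root-face, which is distinguished, and the midpoints of its edges.
\item[(II)] The exterior of a single loop $\gamma$ is fixed, and its holes are filled in as in Lemma \ref{lem:markov}. A vertex is \emph{free} if all its edges lie inside $\gamma$. A face is \emph{free} if it lies inside $\gamma$ and its vertices are free. The \emph{reference points} are the points of $\gamma$, one of which is distinguished.
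\end{enumerate}
We normalise the identification $S=\C$ so that the distinguished point is $0$ and the largest modulus of a reference point is $1$. This determines $\sigma$ and $\delta$. In case (II) we have $\delta\asymp\diam/\diam\gamma$ inside $\gamma$. \emph{Our constants will never depend on the frame.}

An occurrence of a piece is \emph{free} if its faces are. Replacing it by another piece with the same perimeter yields a free occurrence in a map of the same frame. The surgery principle holds in case (II) too, for operations which preserve the exterior.

\subsection{Distortion estimates}

If $F\subset\C$ is compact and $0$ is not in its interior, then
\begin{equation}\label{eq:bdry}
\delta(F)\le C\,\delta(\partial F).
\end{equation}
Indeed, the complement of a small spherical disc containing $\partial F$ is connected and contains $0$ or $\infty$, so it does not meet $F$. The next lemma says that the size of a region is determined, up to constants, by what lies outside it.

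\begin{lem}\label{lem:stable}
Let $S,S'$ be two copies of $\C$, each normalised by a family of reference points, the two families having the same index set. Let $F\subset S$ and $F'\subset S'$ be compact, and let $g:S\setminus F\to S'\setminus F'$ be a conformal bijection with $g(\infty)=\infty$. Suppose that $g$ matches the reference points outside $F$, and that those in $F$ correspond to points of $F'$. Then $\delta(F')\asymp\delta(F)$.
\end{lem}

\begin{proof}
By symmetry it is enough to bound $\delta(F')$ when $t=\delta(F)$ is small. Rotate the sphere so that $F\subset\{|z|<t\}$. Then $g$ is univalent on $\{|z|>t\}$, and there is a M\"obius map $T$ such that $T\circ g(z)=z+O(1/z)$ at infinity. By the area theorem, the values omitted by this function have modulus at most $2t$, and by the maximum principle $|T\circ g(z)-z|\le3t$.

Undo the rotation. We find that $\delta(T(F'))\le Ct$, and that $T$ sends $\infty$ and each reference point of $S'$ to within distance $Ct$ of its counterpart in $S$. Looking at $0$ and $\infty$, we see that $T$ is a map $z\mapsto\lambda z$ followed by a M\"obius map close to the identity. The normalisations force $|\lambda|\asymp1$. Hence $T$ is $C$-bi-Lipschitz, and $\delta(F')\le Ct$.
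\end{proof}

For a vertex $v$, let $\St(v)$ be the union of the half-edges at $v$ and put $\delta_v=\delta(\St(v))$. Let $U_v$ be the open cone of flat radius $4/5$ around $v$. It is a topological disc, since bipartite maps have no self-loops. Let $\lambda_v$ be the ratio of the spherical metric to the hyperbolic metric of $U_v$. For an edge $e$, let $s(e)$ be the ratio of the spherical metric to the flat metric at the midpoint of $e$.

If $\deg v=k$ and $(r,\theta)$ are flat polar coordinates, the hyperbolic density of $U_v$ in the coordinates $(t,\theta)$, where $t=\log(4/(5r))$, is
\begin{equation}\label{eq:hyp}
\frac{3/k}{\sinh(3t/k)}\le\frac1t .
\end{equation}
It is bounded below, uniformly in $k$, when $t$ is bounded.

\begin{lem}\label{lem:star}
In any frame, let $e$ be an edge with a free endpoint and let $v$ be either endpoint of $e$.
\begin{enumerate}
\item[(i)] The function $\log\lambda_v$ is $C$-Lipschitz for the hyperbolic metric, and $\lambda_v(z)\le C\sigma(z,z')$ for all $z\in U_v$ and $z'\notin U_v$.
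\item[(ii)] Each half of $e$ has spherical diameter at least $c\,s(e)$, and $\delta_v\le C(\deg v)^Cs(e)$.
\item[(iii)] The sum of $s(e)^2$ over all such edges is at most $C$.
\end{enumerate}
\end{lem}

\begin{proof}
The cone $U_v$ omits a reference point. In case (I) it omits $0$. In case (II), if it contained $\gamma$ then it would contain the interior of $\gamma$, hence $e$, which is false.

Let $\varrho$ be the ratio of the Euclidean metric to the hyperbolic metric, so that $\lambda_v(z)=2\varrho(z)/(1+|z|^2)$. By Koebe's theorems $\log\varrho$ is $C$-Lipschitz and $\varrho(z)\le C|z-z'|$ for $z'\notin U_v$. In particular $\varrho(z)\le C(1+|z|)$, so $\log(1+|z|^2)$ is $C$-Lipschitz too. The inequality in (i) follows from the first bound on $\varrho$ if $|z'|\le2|z|+1$, and from the second otherwise.

By \eqref{eq:hyp}, $s(e)$ is comparable to the value of $\lambda_v$ at the midpoint of $e$, and half-edges have hyperbolic length at most $\log\deg v+C$. Together with (i) and Koebe's one-quarter theorem, this gives (ii). Finally, the flat discs of radius $1/4$ around the midpoints are disjoint, and by (i) the one at $e$ has spherical area at least $c\,s(e)^2$. This gives (iii).
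\end{proof}

\section{Vertices of large degree}

A face of small degree may have a long spike at a vertex of large degree. This section shows that such spikes are negligible.

\begin{prop}\label{prop:vertices}
In every frame and for every $k\ge1$,
\[Y_k:=\E\Big[\sum_{v\text{ free},\ \deg v=k}\delta_v^2\Big]\le Ce^{-ck}.\]
\end{prop}

The proof uses the following \emph{splitting} of a free vertex $v$ of degree $k$. Fix $d_0\ge2$ with $q_{d_0}>0$. Choose $2j\ge2$ of the edges at $v$ and list them in cyclic order as $e_1,\dots,e_{2j}$, the first being fixed by some rule. For $1\le t\le j$, cut the map along the path formed by $e_t$ and $e_{2j+1-t}$. This opens a quadrangle, which we turn into a face of degree $2d_0$ by hanging a path of $d_0-2$ edges from a copy of $v$. The cuts do not cross. They replace $v$ by free vertices $v_0,\dots,v_j$ of total degree at most $3k$, and the $t$-th new face joins $v_{t-1}$ to $v_t$. The new map $\map'$ belongs to the same frame.

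\begin{lem}\label{lem:split}
Some edge $e'$ of $\map'$ incident to one of the $v_t$ satisfies $\delta_v\le C^jk^Cs(e')$, where $s(e')$ is computed in $\map'$.
\end{lem}

Let us first see how the proposition follows.

\begin{proof}[Proof of Proposition \ref{prop:vertices}]
We bound the number of splittings which lead to a given pair $(\map',e')$. Choose the endpoint $v_t$ of $e'$ and its index $t$. Then follow the chain in both directions, choosing at each vertex the corner which belongs to the next new face; that face determines the next vertex up to $C$ choices. By the inequality of arithmetic and geometric means, there are at most $Ck^2(Ck/j)^{j+1}$ possibilities. The surgery principle, Lemma \ref{lem:split} and Lemma \ref{lem:star}(iii) now give
\[\binom{k}{2j}\,q_{d_0}^{\,j}\,Y_k\le C^jk^C(Ck/j)^{j+1}.\]
Since $\binom k{2j}\ge(k/2j)^{2j}$, we get $Y_k\le k^C(C_1j/k)^j$ for some constant $C_1\ge1$. Take $j=\lfloor k/(3C_1)\rfloor$. The values $k<3C_1$ are covered by Lemma \ref{lem:star}(ii) and (iii).
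\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:split}]
For a chosen edge $e$ with other endpoint $u$, let $W_e\subset U_u$ be the open sector of radius $1/4$ and angle $2\pi/3$ bisected by $e$. These sectors are disjoint. In the surface $S'$ of $\map'$, a corner of a new face has been inserted along $e$, and $W_e$ has become a sector $W'_e$ of angle $4\pi/3$.

Let $F$ be the union of $\St(v)$, of the first three quarters of the chosen edges, and of the circular arcs of the $W_e$. Let $F'$ be the union of the $\St(v_t)$, of the new faces deprived of the sectors $W_e'$ and their apices, and of the circular arcs of the $W_e'$. The map $\Theta:S\setminus F\to S'\setminus F'$ which doubles angles in the sectors and is the identity elsewhere is a homeomorphism. It is $2$-quasiconformal in the sectors and conformal outside them. Let $\psi$ be the quasiconformal homeomorphism of $\C$ fixing $0$ and $1$ whose Beltrami coefficient is that of $\Theta$ in the sectors and zero elsewhere. It is quasisymmetric with a universal control, for the Euclidean and for the spherical metric, and $\Theta\circ\psi^{-1}$ is conformal outside $\psi(F)$.

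We want to apply Lemma \ref{lem:stable} to this last map. Pull the reference points of $S'$ back to $S$. They differ from those of $S$ only by moves inside the sectors, which can occur in case (II). Such a move has bounded hyperbolic length in $U_u$, and some reference point stays outside $U_u$. By Koebe's theorem, the two sets of reference points have comparable diameters and lie at bounded distance from each other. Normalising $\psi(\C)$ therefore changes spherical distances by a bounded factor, and Lemma \ref{lem:stable} gives
\[\delta(\psi(\St(v)))\le C\,\delta(F').\]
The boundary of $F'$ is covered by a connected union of the $\St(v_t)$ and of $2j$ curves. Each curve has bounded hyperbolic length in a cone $U_u$ of $S'$ and passes through the midpoint of an edge incident to some $v_t$. By \eqref{eq:bdry} and Lemma \ref{lem:star}, $\delta(F')\le Ck^Cs(e')$ for one of these incident edges $e'$.

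It remains to show that $\delta(\psi(\St(v)))\ge C^{-j}\delta_v$. This is Teichm\"uller's length--area argument, see \cite[Section V.6]{LV}. Rotate both spheres so that $v=0=\psi(v)$, and let $r\asymp\delta_v$ be the minimum of $1/2$ and of the largest modulus of a point of $\St(v)$. By quasisymmetry, the image of the unit circle stays at distance at least $c$ from $0$, while that of $\{|z|=r\}$ lies within distance $C\delta(\psi(\St(v)))$ of $0$. Write $K_\psi$ for the dilatation of $\psi$. Integrating the derivative of $\log|\psi|$ along rays and using the Cauchy--Schwarz inequality, we obtain
\[\log\frac{c}{\delta(\psi(\St(v)))}\le\frac1{2\pi}\int_{r<|z|<1}K_\psi(z)\frac{\d^2z}{|z|^2}\le\log\frac1r+\sum_e\int_{W_e\cap\{|z|<1\}}\frac{\d^2z}{|z|^2}.\]
Since $v\notin U_u$, Lemma \ref{lem:star}(i) bounds each of the last $2j$ integrals by $C$ times the hyperbolic area of $W_e$ in $U_u$. That area is at most $C$ by \eqref{eq:hyp}.
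\end{proof}

By \eqref{eq:bdry} and the Cauchy--Schwarz inequality, a free face satisfies $\delta(f)^2\le C\deg(f)\sum_v\delta_v^2$, where $v$ runs over its corners. Proposition \ref{prop:vertices} thus implies, for every $D\ge1$,
\begin{equation}\label{eq:small}
\E\Big[\sum_{f\text{ free},\ \deg f\le2D}\delta(f)^2\Big]\le CD .
\end{equation}

\section{Faces of large degree}

We now prove the following extension of Theorem \ref{thm:intro_faces}. To recover the latter, condition on the degree of the root-face and note that this face contributes at most $C\pi_d$.

\begin{thm}[Faces in a frame]\label{thm:faces}
In every frame and for every $d\ge1$,
\[\E\Big[\sum_{f\text{ free},\ \deg f=2d}\delta(f)^2\Big]\le C\,d\,\pi_d.\]
\end{thm}

Fix the frame. For a free occurrence $H$, let $\delta^*(H)$ be the supremum of $\delta(H')$ over all replacements $H'$ of $H$ by a piece with the same perimeter, each measured in its own surface. This is a function of the outside, and $\delta^*(H)\asymp\delta(H)$ by Lemma \ref{lem:stable}. By the surgery principle and \eqref{eq:p}, there are numbers $G(p)\in[0,\infty]$ such that for every piece $\h$,
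\begin{equation}\label{eq:transfer}
\E\Big[\sum_y\ind{\h\text{ has a free occurrence }H\text{ at }y}\,\delta^*(H)^2\Big]=\p(\h)\,G(p(\h)).
\end{equation}
If $\h$ is a single face of degree $2d$, then $\p(\h)=\pi_d$ and each free face of that degree is counted $2d$ times. So it suffices to prove that $G(d)\le Cd^2$, and \eqref{eq:transfer} lets us estimate $G(d)$ with pieces of our choice.

From each oriented edge $y$, start a Brownian motion at the centre of the triangle to the right of $y$. Each time it hits the boundary of the current piece, peel the edge that is hit. Stop as soon as the half-perimeter equals $d$, and call the exploration \emph{successful} if this happens and \eqref{eq:success} holds. Given the map, let $\m$ be the measure on pairs $\omega=(y,\text{stopped path})$ obtained by summing the laws of these motions over $y$, and keeping only the successful explorations whose final occurrence $H(\omega)$ is free.

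The probability of following a given sequence of peeled edges and pieces is zero if the last piece does not occur at $y$. Otherwise it depends only on the sequence. Summing \eqref{eq:transfer} over the successful sequences therefore gives $G(d)$ times the probability of success from the root-edge of $\Map_\infty$. By Lemma \ref{lem:hit},
\begin{equation}\label{eq:G}
c\,G(d)\le\E\int\delta(H)^2\,\d\m\le G(d).
\end{equation}

Say that $\omega'$ \emph{runs into} $\omega$ if, at some step, its current piece has no face in common with $H(\omega)$ and the edge about to be peeled leads to a face of $H(\omega)$. Let $N(\omega)$ be the $\m$-mass of the $\omega'$ which start in $H(\omega)$ or run into $\omega$. Put $a_d=\max_{p\le d}G(p)/p^2$ and $K'=K+1$. We need three lemmas.

\begin{lem}\label{lem:apriori}
We have $a_d\le Cd^{10}$.
\end{lem}

\begin{lem}\label{lem:trace}
If $X(\omega)$ is the trace of the stopped path, then $\int\delta(X)^2\,\d\m\le Cd^2$ for every map.
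\end{lem}

\begin{lem}\label{lem:overlap}
We have $\E\int\delta(H)^2N\,\d\m\le Ca_{K'd}\,d^4$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:faces}]
Suppose that $H(\omega)$ and $H(\omega')$ share a face and that $\omega'$ does not start in $H(\omega)$. Consider the first step at which $\omega'$ acquires a face of $H(\omega)$. Either $\omega'$ runs into $\omega$, or it fills in a hole. In the second case the hole contains all of $H(\omega)$, whose faces are connected through edges, and so $\omega$ starts in $H(\omega')$. Thus, of two explorations sharing a face, at least one is counted in the $N$ of the other.

Let $R\ge1$. For a face $f$, the set $A_f=\{\omega:f\subset H(\omega),\ N(\omega)\le Rd^2\}$ has finite mass by local finiteness. By the above, $\m(A_f)^2\le2\int_{A_f}N\,\d\m$, so $\m(A_f)\le2Rd^2$.

The boundary of $H(\omega)$ is covered by faces discovered by the exploration. These touch $X(\omega)$ and have degree at most $2Kd$. By \eqref{eq:bdry}, $\delta(H)\le C\delta(X)+C\max_f\delta(f)$, the maximum being over these faces. Separating the cases $N\le Rd^2$ and $N>Rd^2$, we get
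\[\int\delta(H)^2\,\d\m\le C\int\delta(X)^2\,\d\m+CRd^2\sum_{\substack{f\text{ free}\\ \deg f\le2Kd}}\delta(f)^2+\frac1{Rd^2}\int\delta(H)^2N\,\d\m .\]
Take expectations. Bound the faces of degree at most $2D$ by \eqref{eq:small} and the others by \eqref{eq:transfer}. With \eqref{eq:G} and Lemmas \ref{lem:trace} and \ref{lem:overlap}, this yields
\[a_d\le CRD+\theta\,a_{K'd},\qquad\text{where}\quad\theta=CR\sum_{p>D}p\,\pi_p+\frac CR .\]
By \eqref{eq:FV} we can choose $R$, and then $D$, so that $\theta\le K'^{-10}/2$. Iterating the inequality and using Lemma \ref{lem:apriori}, we find $a_d\le2CRD$.
\end{proof}

We turn to the three lemmas.

\begin{proof}[Proof of Lemma \ref{lem:apriori}]
In this proof only, drive the exploration by the simple random walk on the dual, started at the face to the right of $y$. While the piece has size at most $Kd^2$, there are at most $Kd^2$ peeling steps, and each takes a mean time at most $Cd^4$ by the commute time identity. We may therefore add to the definition of success that the walk takes at most $Cd^6$ steps, and keep a probability of success at least $c_0$ in $\Map_\infty$. Then \eqref{eq:G} still holds.

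The degree measure is stationary for the walk, so the explorations which visit a face $f$ have mass at most $Cd^6\deg f\le Cd^8$. The visited faces form a connected set which covers $\partial H$, and there are at most $Kd^2$ of them. Hence $\delta(H)^2\le Cd^2\sum_{f\text{ visited}}\delta(f)^2$. Now \eqref{eq:small} with $D=Kd^2$ gives $G(d)\le Cd^{12}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:trace}]
Parametrise the paths as Brownian motions $B$ on the round sphere, and identify each $y$ with its starting point. The \emph{fill} of a path is the complement of the component of $\infty$ in its complement. The trace $X(\omega)$ lies in the interior of the final piece, which is an open disc embedded in $S$. So its fill avoids $0$ and contains at most $n=Kd^2$ starting points.

For a set $\Pi$ of starting points and $y\in\Pi$, let $\tau_y$ be the first time at which the fill of the path contains a point of $(\Pi\cup\{0\})\setminus\{y\}$. Write $E_x$ for the expectation when $B$ starts at $x$. We claim that
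\begin{equation}\label{eq:tau}
\sum_{y\in\Pi}E_y[\tau_y]\le C .
\end{equation}
This implies the lemma. Indeed $E[\delta(B[0,\tau])^2]\le CE[\tau]$ for every stopping time $\tau$, by Doob's inequality applied up to time $\tau\wedge1$ to the $\mathbb R^3$-valued martingale $B_t+\int_0^tB_s\,\d s$. Now let $\Pi$ contain each starting point independently with probability $1/(2n)$. Given $\omega$, with probability at least $1/(4n)$ its starting point $y$ is the only point of $\Pi$ in the fill of $X(\omega)$, and then $\omega$ stops no later than $\tau_y$. Hence $\int\delta(X)^2\d\m\le Cn$.

To prove \eqref{eq:tau}, let $r_y$ be the distance from $y$ to the nearest point $y'$ of $(\Pi\cup\{0,\infty\})\setminus\{y\}$, and let $D_y$ be the spherical disc of radius $r_y/4$ around $y$. The discs $2D_y$ are disjoint, so $\sum_y r_y^2\le C$. We make two observations.

First, from any point of $D_y$ the motion has probability at least $c$ to close, within time $r_y^2$, a loop around $y'$ at distance at most $r_y/10$ from $y'$. Such a loop separates $y'$ from $0$ or from $\infty$, so $\tau_y$ has then occurred. The mean time spent in $D_y$ before $\tau_y$ is therefore at most $Cr_y^2$.

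Second, from any starting point, the mean number of $y\in\Pi$ such that $D_y$ is hit before $\tau_y$ is at most $C$. Indeed, each time a new disc $D_y$ is hit, the motion has probability at least $c$ to surround $y$ before leaving $2D_y$, and all the other times $\tau_{z}$, $z\ne y$, have then occurred.

Start at $y$ and stop at an independent random radius, chosen so that the position is uniform in $D_y$. This takes a mean time at most $Cr_y^2$, and forgetting this first part of the path can only increase $\tau_y$. The motion is reversible for the spherical area $\d x$, and a fill does not depend on the direction of time. Therefore
\[E_y[\tau_y]\le Cr_y^2+\frac C{r_y^2}\int_{D_y}E_x[\tau_y]\,\d x=Cr_y^2+\frac C{r_y^2}\int E_x\Big[\int_0^{\tau_y}\ind{B_t\in D_y}\d t\Big]\d x .\]
By the first observation, the last term is at most $C\int E_x[\ind{D_y\text{ is hit before }\tau_y}]\,\d x$. Summing over $y$ and using the second observation gives \eqref{eq:tau}.
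\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:overlap}]
The $\omega'$ which start in $H(\omega)$ have mass at most $Kd^2$. By \eqref{eq:G} they contribute at most $Kd^2G(d)$.

Suppose that $\omega'$ runs into $\omega$. Let $\h$ be the final piece of $\omega$, and let $\h'$ be the piece of $\omega'$ at that step, with half-perimeter $p'\le Kd$. Glue the edge of $\h'$ which is about to be peeled to the appropriate one of the $2d$ boundary edges of $\h$. We obtain a piece $\h''$ of half-perimeter $d+p'-1\le K'd$. It has a free occurrence at the starting edge of $\omega$, which contains $H(\omega)$ and determines the starting edge of $\omega'$. By \eqref{eq:p},
\[\p(\h'')=\p(\h)\,\p(\h')\,\frac{h(d+p'-1)}{h(d)\,h(p')}\le C\,\frac{\p(\h)\,\p(\h')}{h(p')} .\]
Apply \eqref{eq:transfer} to $\h''$. Then sum over the $2d$ gluings, over the successful sequences for $\omega$, and over the initial sequences for $\omega'$ together with the next peeled edge, each sequence being weighted by the probability that the motion follows it. The contribution is at most
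\[2d\cdot Ca_{K'd}\,d^2\cdot\sum_{n\ge0}\E\Big[\frac{\ind{P_n\le Kd}}{h(P_n)}\Big],\]
where $P$ is the perimeter process in $\Map_\infty$. By Lemma \ref{lem:hit} this is at most $Ca_{K'd}\,d^4$.
\end{proof}

\section{Effective resistance}

In this section the map has law $\P_\infty^{(\ell)}$ and is normalised as in case (I). Draw the dual in $S$ by joining the centre of each face to the midpoints of its edges with flat segments, and erase the part inside the root-face. Let $\Gamma$ be a family of simple curves in this drawing. Its \emph{modulus} $\Mod(\Gamma)$ is the infimum of $\sum_e\rho(e)^2$ over the functions $\rho\ge0$ on dual edges which give length at least $1$ to every curve of $\Gamma$. Here the length of a curve is the sum of $\rho(e)$ over the edges of which it covers a non-trivial arc.

\begin{thm}[Conductance of an annulus]\label{thm:annulus}
Let $\Gamma$ be the family of simple curves in the drawing which join the closed unit disc to the circle $\{|z|=100\}$. For every $\eta>0$ there is $C_\eta<\infty$ such that
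\[\P^{(\ell)}_\infty\big(\Mod(\Gamma)\le C_\eta\big)\ge1-\eta\qquad\text{for all }\ell\ge1.\]
\end{thm}

The main theorem follows at once.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The effective conductance between a vertex and infinity is the modulus of the infinite simple paths issued from it, see \cite[Chapter 2]{LP}. Every such path from the root-face contains a curve of $\Gamma$.

Let $(\h_n)$ be a peeling exploration which exhausts $\Map_\infty$, for instance the one that always peels an oldest boundary edge. Let $\mathsf C_n$ be the effective conductance in $\Map_\infty^\dagger$ between the faces of $\h_n$ and infinity. Contracting these faces gives, up to self-loops, the dual of the outside, whose conditional law is $\P_\infty^{(P_n)}$. Hence $\P(\mathsf C_n>C_{1/2}\mid\h_0,\dots,\h_n)\le1/2$. By L\'evy's zero--one law, the event $\{\mathsf C_n>C_{1/2}\text{ for all }n\ge n_0\}$ is negligible for each $n_0$. But if $\Map^\dagger_\infty$ is transient then $\mathsf C_n\to\infty$, because a unit flow of finite energy has vanishing energy outside $\h_n$.
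\end{proof}

The idea behind Theorem \ref{thm:annulus} is to start from the Euclidean length, which has bounded energy away from the large faces. A curve can cross a large face for free, so we make it pay a toll in an annulus around the face. The cost of the toll is the squared size of that annulus times its conductance, and this conductance is bounded in the same way at a smaller scale. When several large faces are close together, the annulus has to surround all of them.

\subsection{Defects and bad boxes}

Let $D,D_1\ge1$. A \emph{large object} is a face of degree greater than $2D$ other than the root-face, or a set $\St(v)$ with $\deg v>D_1$; the latter is free if $v$ is. For a large object $x$, let $x^+$ be the union of $x$ and of all the edges incident to a vertex lying in $x$. Thus $x$ is free for a loop exactly when $x^+$ lies inside it. By Proposition \ref{prop:vertices} and Theorem \ref{thm:faces}, in every frame
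\begin{equation}\label{eq:eps}
\E\Big[\sum_{x\text{ large and free}}\delta(x)^2\Big]\le\varepsilon:=Ce^{-cD_1}+C\sum_{d>D}d\,\pi_d .
\end{equation}
By Lemma \ref{lem:star}(ii) there is $\Lambda_1=CD_1^C\ge10$ such that, whenever $\deg v\le D_1$, the size $\delta_v$ is at most $\Lambda_1$ times the spherical diameter of either half of any edge at $v$. Put $\Lambda=5\Lambda_1^2$. \emph{By choosing $D_1$ and then $D$, we can make $\Lambda^2\varepsilon$ as small as we wish.}

A \emph{defect} is a set $x^+$, where $x$ is large and $\delta(x^+)\le\Lambda\delta(x)$. Every large object lies within distance $2\delta(\Delta)$ of some defect $\Delta$. To see this, suppose that $\delta(x^+)>\Lambda\delta(x)$. Either a vertex $v$ of $x$ has $\delta_v>\Lambda_1\delta(x)$, or there is no such vertex and a neighbour $u$ of a vertex of $x$ has $\delta_u>\Lambda_1^2\delta(x)$. In both cases we have found a large object $x'$, namely $\St(v)$ or $\St(u)$, with $\delta(x')\ge10\delta(x)$ and $\sigma(x,x')\le\delta(x')/10$. We repeat this step. The process stops since $\delta$ is bounded, and summing a geometric series gives the claim.

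Put $L=10^4$ and $r_n=L^{-n}$. A \emph{box} $Q$ of level $n\ge0$ is an open Euclidean disc of radius $r_Q=r_n$ centred at a point of $r_n\Z^2$. The boxes of each level cover the plane. We use the following terms for a box $Q$ of level $n$.
\begin{itemize}
\item $Q$ is a \emph{seed} if $2Q$ contains a defect whose Euclidean diameter lies in $(r_{n+1},r_n]$.
\item $Q$ is \emph{bad} if it is a seed or, inductively, if two bad boxes of level $n+1$ have their centres in $2Q$ and at distance at least $100r_{n+1}$ from each other.
\item $Q$ is \emph{clear} if $3Q$ is disjoint from $10Q''$ for every bad box $Q''$ of level at most $n$.
\item The \emph{ring} $\mathcal R(Q)$ is the set of boxes of level $n$ which meet the circle $\partial(1000Q)$.
\end{itemize}
By local finiteness, a bounded set contains finitely many bad boxes. Given a large constant $J$, we can therefore define, by downward induction on the level,
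\begin{equation}\label{eq:Zbox}
\mathcal Z(Q_0)=1+J\sum_Q\Big(\frac{r_Q}{r_{Q_0}}\Big)^2\sum_{Q'\in\mathcal R(Q)}\mathcal Z(Q'),
\end{equation}
where $Q$ runs over the bad boxes smaller than $Q_0$ and centred in $3Q_0$. Note that $6Q'\subset4Q_0$ in this sum.

Let $\mathcal E$ be the event that every defect has spherical diameter at most $10^{-10}$. By \eqref{eq:eps}, $\P^{(\ell)}_\infty(\mathcal E^c)\le C\Lambda^2\varepsilon$. On $\mathcal E$, no box of level $0$ centred in $\{|z|<200\}$ is a seed, and every large face which meets this disc is contained in $10Q$ for some seed $Q$. Let $\kappa(Q)$ be the modulus of the curves joining $Q$ to the complement of $2Q$.

\begin{prop}\label{prop:det}
Suppose that $J$ exceeds an absolute constant. On $\mathcal E$, every clear box $Q_0$ with $4Q_0\subset\{|z|<200\}$ satisfies $\kappa(Q_0)\le C_D\,\mathcal Z(Q_0)$.
\end{prop}

\begin{prop}\label{prop:prob}
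Let $\mathcal Q$ be the set of boxes of level $0$ centred in $\{50<|z|<150\}$. If $\Lambda^2\varepsilon$ is small enough, depending on $J$ but not on $\ell$, then $\E[\mathcal Z(Q_0)]\le C$ for all $Q_0\in\mathcal Q$. The constant $C$ does not depend on $J$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:annulus}]
Choose $J$ large and then $\Lambda^2\varepsilon$ small. By Proposition \ref{prop:prob}, with probability at least $1-\eta$ the event $\mathcal E$ holds and $\sum_{Q_0\in\mathcal Q}\mathcal Z(Q_0)<JL^{-2}$. In that case, by \eqref{eq:Zbox}, no bad box of level $1$ is centred in $3Q_0$ for any $Q_0\in\mathcal Q$. So no box of $\mathcal Q$ is bad, and the boxes of level $0$ which meet $\{|z|=100\}$ are clear. Each curve of $\Gamma$ joins one of these boxes $Q_0$ to the complement of $2Q_0$. The modulus is subadditive, so Proposition \ref{prop:det} gives $\Mod(\Gamma)\le C_DJL^{-2}$.
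\end{proof}

\subsection{The deterministic bound}

\begin{proof}[Proof of Proposition \ref{prop:det}]
Let $n_0$ be the level of $Q_0$ and let $r=r_{n_0}$. We first show that for each large face $f$ meeting $2Q_0$, there is a bad box $Q=Q(f)$ of level $n>n_0$ such that $f\subset11Q$ and all the boxes of $\mathcal R(Q)$ are clear.

A seed $Q$ with $f\subset10Q$ has level greater than $n_0$, because $Q_0$ is clear. Among the bad boxes of level greater than $n_0$ with $f\subset11Q$, choose one of minimal level $n$. Suppose that some $Q'\in\mathcal R(Q)$ is not clear, because of a bad box $Q''$ of level $m\le n$. If $m<n$, every point of $f$ is within distance $1020r_n<r_{n-1}$ of $10Q''$. If $m=n$, the distance between the centres of $Q$ and $Q''$ lies between $900r_n$ and $1100r_n$. A box of level $n-1$ containing the centre of $Q$ is then bad, and we call that box $Q''$ instead. In both cases there is a bad box $Q''$ of level $m<n$ such that $f$ lies within distance less than $r_{n-1}$ of $10Q''$. If $m\le n_0$, this contradicts the fact that $Q_0$ is clear. If $m>n_0$, then $f\subset11Q''$, which contradicts the minimality of $n$. This proves the assertion. The box $Q(f)$ is centred in $3Q_0$, so it appears in \eqref{eq:Zbox}.

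Let $\rho_0(e)$ be the Euclidean length of the part of the dual edge $e$ which lies in $2Q_0$ and in faces of degree at most $2D$. Such faces have finitely many shapes. By Koebe's theorem, each of their dual half-edges can be cut into at most $C_D$ segments, each contained in a chart where the embedding is $C$-bi-Lipschitz up to scaling, and in such a way that no point lies in more than $C_D$ charts. The squared length of the part of a segment in $2Q_0$ is at most $C_D$ times the area of the part of its chart in $3Q_0$. Hence $\sum_e\rho_0(e)^2\le C_Dr^2$.

For each pair $(Q,Q')$ in \eqref{eq:Zbox} with $Q'$ clear, let $\rho_{Q'}$ realise $\kappa(Q')$. Let $\rho_1$ be the pointwise maximum of the functions $r_Q\,\rho_{Q'}$.

Follow a simple curve from $Q_0$ until it leaves $2Q_0$. Whenever no run is in progress and the curve is in a large face $f$, begin a \emph{run}, which lasts until the curve leaves $1000Q(f)$. A run displaces the curve by at most $2000r_{Q(f)}\le r/5$, and only the last run can be incomplete. A complete run ends in some $Q'\in\mathcal R(Q(f))$ and begins outside $2Q'$, so its $\rho_1$-length is at least $r_{Q(f)}$. A run begun in $f$ lasts beyond $f$, so each edge is shared by a bounded number of runs. Between runs, the displacement is at most the $\rho_0$-length. The total displacement is at least $r$, and therefore $C(\rho_0+\rho_1)/r$ gives the curve length at least $1$. It follows that
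\[\kappa(Q_0)\le C_D+C\sum_Q\Big(\frac{r_Q}{r}\Big)^2\sum_{Q'\in\mathcal R(Q)\text{ clear}}\kappa(Q'),\]
with an absolute constant $C$. For $J\ge C$ we conclude by downward induction on the level.
\end{proof}

\subsection{The probabilistic bound}

Resampling a part of the map moves the rest with respect to the grid of boxes. We therefore bound $\mathcal Z$ by a quantity attached to a loop, which does not refer to the grid.

Let $\gamma$ be a loop and let $x$ be a large object, free for $\gamma$. We say that $(x,\gamma_1,\dots,\gamma_m)$ is a \emph{cluster} in $\gamma$ if there is a plane binary tree with $m+1$ leaves, whose nodes $u$ carry Euclidean discs $B_u$, with the following properties.
\begin{itemize}
\item The double of the disc of the root lies inside $\gamma$.
\item If $u',u''$ are the children of $u$, then $2B_{u'}$ and $2B_{u''}$ are disjoint subsets of $B_u$, and the radii of $B_{u'}$ and $B_{u''}$ are at least $L^{-2}$ times that of $B_u$.
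\item The disc of one leaf contains $x^+$, and the discs of the other leaves contain $\gamma_1,\dots,\gamma_m$, from left to right. Each of these sets has diameter at least $L^{-2}$ times the radius of its disc.
\end{itemize}
Say that the tuple is a \emph{potential cluster} if it is a cluster for some filling of the holes of the exterior of $\gamma_1,\dots,\gamma_m$. This property depends only on $x$ and on that exterior.

\begin{lem}\label{lem:cluster}
(i) If the holes of a cluster are refilled in any way, the ratio $\diam x/\diam\gamma$ is multiplied by at least $C^{-m}$.

(ii) Given the map, $\gamma$ and $x$, the tuples $(\gamma_1,\dots,\gamma_m)$ which form a potential cluster with $x$ have $\mu^{\otimes m}$-mass at most $C^m$.
\end{lem}

\begin{proof}
Refill the holes of a cluster. The new embedding is obtained from the old one by a map $g$ which is univalent outside the closed interiors of the $\gamma_i$. Both claims are invariant under similarities, so we may assume that $g(z)=z+O(1/z)$.

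For an inner node $u$, the map $g$ is univalent on $2B_u\setminus(\overline B_{u'}\cup\overline B_{u''})$. By Koebe's theorem, $|g'|$ varies by a bounded factor on the connected set $\frac32\overline B_u\setminus(\frac32B_{u'}\cup\frac32B_{u''})$. For each node, pick a point on the circle $\partial(\frac32B_u)$. Let $z_u$ be its image, and let $t_u$ be the radius of $B_u$ multiplied by the value of $|g'|$ at that point. For adjacent nodes we obtain
\begin{equation}\label{eq:tree}
t_u\asymp t_{u'}\qquad\text{and}\qquad|z_u-z_{u'}|\le Ct_u.
\end{equation}
On the circle of the root, $|g'|\asymp1$. The tree has depth at most $m$, and $g$ is univalent on the double of the disc containing $x^+$. Hence $\diam g(x)\ge C^{-m}\diam x$. Since $g$ preserves the logarithmic capacity of $\gamma$, which is comparable to its diameter, (i) follows.

At each leaf $u$, the image of the set it carries lies within distance $Ct_u$ of $z_u$ and has diameter at least $ct_u$. For $x^+$ this is Koebe's theorem. The image of a loop lies inside $g(\partial(\frac32B_u))$, at distance at least $ct_u$ from this curve, by Koebe's theorem in $2B_u\setminus\overline B_u$. The curves joining the loop to $\partial(\frac32B_u)$ have conformal modulus at least $c$, and this modulus is preserved. So the new loop cannot have diameter much smaller than $t_u$.

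Every potential cluster in a given map therefore carries points $z_u$ and scales $t_u$ with these properties. Attach to each node a dyadic square containing $z_u$, of side in $(t_u/2,t_u]$. There are at most $C^m$ trees with a marked leaf. Given $x$, there are at most $C$ choices for the square of its leaf, and then, by \eqref{eq:tree}, at most $C$ choices for each further node. Given its square, each loop ranges over a set of mass at most $C$. This proves (ii).
\end{proof}

Call a loop $\gamma$ \emph{occupied} if it has a free large object $x$ with $\diam x\ge\diam\gamma/(A_0\Lambda)$, where $A_0$ is an absolute constant fixed below. Given $A\ge1$, put $Z_0=1$ and
\[Z_{j+1}(\gamma)=1+\Lambda^2\sum_x\Big(\frac{\diam x}{\diam\gamma}\Big)^2\sum_{m\ge1}A^m\int Z_j(\gamma_1)\prod_{i=2}^m\ind{\gamma_i\text{ is occupied}}\,\mu(\d\gamma_1)\cdots\mu(\d\gamma_m).\]
Here $x$ runs over the large objects which are free for $\gamma$, and the integral is over the tuples which form a cluster with $x$ in $\gamma$. The sequence increases to a limit $Z(\gamma)$, which satisfies the same equation.

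\begin{lem}\label{lem:Z}
If $A\Lambda^2\varepsilon$ is small enough, then $\E[Z(\gamma)]\le2$ in every frame of type (II).
\end{lem}

\begin{proof}
Assume the bound for $Z_j$ in all such frames, and consider the term of index $m$ in $Z_{j+1}$. Condition on $x$ and on the exterior of $\gamma_1,\dots,\gamma_m$. Only potential clusters contribute, and by Lemma \ref{lem:markov} the contents of the $m$ loops are independent.

The event that $\gamma_i$ is occupied also depends on the contents of the other loops, so we first weaken it. In a cluster, refilling the other loops changes the embedding by a map which is univalent on the double of the disc of $\gamma_i$. Thus, if $\gamma_i$ is occupied, it remains occupied, with $CA_0$ in place of $A_0$, when the other loops receive fixed contents. This weaker event depends only on the content of $\gamma_i$. By \eqref{eq:eps} and Markov's inequality, its probability is at most $C\Lambda^2\varepsilon$.

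Likewise, we replace $\diam x/\diam\gamma$ by its supremum over the fillings which give a cluster. This supremum is fixed by the conditioning, and by Lemma \ref{lem:cluster}(i) it is at most $C^m$ times the value of the ratio for any filling.

We now integrate over the content of $\gamma_1$, the others being fixed. This gives a factor at most $2$ by the induction hypothesis. Integrating over the other contents gives a factor at most $(C\Lambda^2\varepsilon)^{m-1}$. By Lemma \ref{lem:cluster}(ii) and \eqref{eq:eps}, the term of index $m$ has mean at most
\[2\Lambda^2(CA)^m(C\Lambda^2\varepsilon)^{m-1}\,\E\Big[\sum_x\Big(\frac{\diam x}{\diam\gamma}\Big)^2\Big]\le2(CA\Lambda^2\varepsilon)^m .\]
These bounds add up to at most $1$ when $A\Lambda^2\varepsilon$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:prob}]
Let $\mathcal L(Q)$ be the set of loops in $6Q$ which surround $5Q$. Its mass $\mu_0>0$ does not depend on $Q$. We claim that, if $A$ is large in terms of $J$, then
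\begin{equation}\label{eq:compare}
\mathcal Z(Q_0)\le Z(\gamma)\qquad\text{whenever }6Q_0\subset\{0<|z|<200\}\text{ and }\gamma\in\mathcal L(Q_0).
\end{equation}
We argue by downward induction on the level. Consider a pair $(Q,Q')$ in \eqref{eq:Zbox}. Unfolding the definition of a bad box gives a binary tree of boxes rooted at $Q$, with some number $m\ge1$ of leaves $Q_1,\dots,Q_m$, which are seeds. Let $x_i^+\subset2Q_i$ be corresponding defects. The spherical and Euclidean metrics are comparable in $\{|z|<200\}$, so $\diam x_i^+\le C\Lambda\diam x_i$. We can thus fix $A_0$ so that every loop of $\mathcal L(Q_i)$ is occupied.

Put $x=x_1$, and take any $\gamma_1\in\mathcal L(Q')$ and $\gamma_i\in\mathcal L(Q_i)$ for $i\ge2$. This tuple is a cluster in $\gamma$. Indeed, give each box of the tree its sixfold disc, and add a new root with disc $2000Q$, whose left child is $Q'$ and whose right child is $Q$. These tuples have mass $\mu_0^m$, and $\mathcal Z(Q')\le Z(\gamma_1)$ by induction. Moreover $r_Q\le L^m\diam x^+$, so
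\[\frac{r_Q}{r_{Q_0}}\le CL^m\Lambda\,\frac{\diam x}{\diam\gamma}.\]
Finally, at most $Cm$ pairs $(Q,Q')$ give the same $x$ and $m$, because $x^+\subset3Q$ and the level of $Q$ can take at most $m$ values. Hence \eqref{eq:compare} holds as soon as $A^m\ge CJmL^{2m}\mu_0^{-m}$ for all $m\ge1$.

Now let $Q_0\in\mathcal Q$ and $\gamma\in\mathcal L(Q_0)$, and refill the holes of $\gamma$. The embedding changes by a map $g(z)=z+O(1/z)$ which is univalent outside $6Q_0$, and hence $C$-bi-Lipschitz on the closed unit disc. After normalisation, the new loop therefore has diameter at least $c$ and lies in $\{|z|\le C\}$. So, in any map, the loops which belong to $\mathcal L(Q_0)$ after some refilling have mass at most $C$, and being such a loop depends only on the exterior. By \eqref{eq:compare} and Lemmas \ref{lem:markov} and \ref{lem:Z},
\[\E[\mathcal Z(Q_0)]\le\frac1{\mu_0}\,\E\int_{\mathcal L(Q_0)}Z(\gamma)\,\mu(\d\gamma)\le\frac{2C}{\mu_0},\]
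provided that $A\Lambda^2\varepsilon$ is small enough.
\end{proof}

\end{document}
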